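\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\rh}{\hat r}
\newcommand{\zb}{\bar z}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ls}{\lesssim}
\newcommand{\lss}{\lessapprox}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

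\title{Finite-time bubble towers for harmonic map flow into the 2-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By showing that the antiholomorphic part of the differential decays across each bubble of a tower, we construct, for every $n\geq 2$, smooth solutions of harmonic map flow from $S^2$ or $\R^2$ to the round $S^2$ in which $n$ bubbles form at the same point at a finite first singular time. We also determine the asymptotics of all $n$ scales.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a Riemannian surface and let $u:\Sigma\times[0,T)\to S^2\subset\R^3$ be a smooth solution of harmonic map flow
$$\frac{\pa u}{\pa t}=\Delta_\Sigma u+|du|^2u,$$
which decreases the energy $E(u)=\frac12\int_\Sigma|du|^2\,dV$. By the work of Struwe \cite{Struwe}, a singularity at a time $T<\infty$ is caused by harmonic spheres bubbling off at finitely many points, and Chang, Ding and Ye \cite{CDY} showed that such singularities occur. Along sequences of times $t_i\nearrow T$ the maps $u(t_i)$ split into the body map $u(T)$ and a tree of bubbles at each singular point \cite{Qing,DingTian,JLS}.

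This theory allows any number of bubbles at one point. It has long been open whether more than one can actually form there in finite time; see for instance \cite{vdH} and the introduction of \cite{DdPW}. The singular solutions of \cite{CDY,RS1,RS2,DdPW} have one bubble at each singular point, and under rotational symmetry the answer is negative. Van der Hout \cite{vdH} and Kim \cite{Kim} excluded finite-time bubble trees for $1$-equivariant flows, while in the higher equivariance classes there is no finite-time blow-up at all \cite{KimMerle,Samuelian,JeongKim}. Bubble trees are known at infinite time \cite{ToppingTree,KimMerle}, and at finite time for wave maps \cite{JK,KP}. For the target $S^2\times S^2$ they can be produced by pairing two independent flows.

The question matters for the regularity theory. Rupflin, Waldron and Woodward \cite{RWW} recently proved Topping's conjecture \cite{ToppingWinding} on the continuity of $u(T)$, for analytic targets, at points where only one bubble forms. We show here that this hypothesis can fail for the round sphere, with any number of bubbles.

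From now on $\Sigma$ is the unit sphere or the Euclidean plane. We write its metric as $4\mu^{-1}|dz|^2$, where $\mu=(1+|z|^2)^2$ or $\mu=1$, and we identify the target with $\C\cup\{\infty\}$ by stereographic projection.

\begin{defn}
Given nonzero real numbers $\la=(\la_1,\dots,\la_n)$, put $\la_0=1$ and
$$p_j=\la_0\cdots\la_{j-1}\,z^{n+1-j}\quad(0\le j\le n+1),\qquad P=\sum_{j\text{ even}}p_j,\qquad Q=\sum_{j\text{ odd}}p_j .$$
The \emph{tower} with scales $\la$ is the rational map $U_\la=P/Q$.
\end{defn}

If $1\gg|\la_1|\gg\dots\gg|\la_n|$, then $U_\la$ looks like the identity with $n$ concentric bubbles of degree one attached at the origin.

\begin{thm}\label{thm:main}
Let $\Sigma$ be $S^2$ or $\R^2$ and let $n\ge2$. There exist a smooth solution $u:\Sigma\times[0,T)\to S^2$ of harmonic map flow with $T<\infty$, smooth real functions $\la_1(t),\dots,\la_n(t)$ and a constant $\kappa>0$ with the following properties as $t\nearrow T$.
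\begin{enumerate}
\item The maps $u(t)$ converge smoothly to a map $u(T)$ away from $z=0$, and
$$\tfrac12|du(t)|^2dV\rightharpoonup\tfrac12|du(T)|^2dV+4\pi n\,\de_0 .$$
\item For $j=1,\dots,n$, the maps $u(\la_j(t)z,t)$ converge smoothly on compact subsets of $\C\setminus\{0\}$ to $z$ if $j$ is even and to $1/z$ if $j$ is odd.
\item The scales satisfy
\begin{equation}\label{eq:rates}
|\la_j(t)|=(1+o(1))\,\frac{\kappa^j}{j!\,2^{j(j-1)/2}}\,\frac{(T-t)^j}{|\log(T-t)|^{j(j+3)/2}} .
\end{equation}
\item There are no necks: $\operatorname{dist}\bigl(u(z,t),U_{\la(t)}(z)\bigr)\le C|z|\log(e/|z|)$ for $|z|\le1$ and $t<T$.
\end{enumerate}
The solution has degree $n+1$, and its energy can be taken arbitrarily close to $4\pi(n+1)$.
\end{thm}

We first explain what makes the bubbles collapse together. They all have the same orientation, which is impossible for adjacent bubbles of an equivariant map. Hence $U_\la$ is exactly harmonic, and there is no interaction energy between the bubbles. A small antiholomorphic perturbation of the body map forces $\la_1$ to zero in finite time. The inner bubbles are shielded from this force. They therefore move so that $\pa_tU_\la$ is almost $L^2$-orthogonal to their own variations. With $y_j=-\log|\la_j|$ and $\rho_j=\la_j/\la_{j-1}$, this condition reads, to leading order,
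$$2\,\bigl|\log|\rho_j|\bigr|\,y_j'+\frac{\rho_{j-1}}{\rho_j}\,y_{j-1}'=0\qquad(2\le j\le n).$$
The second term involves three consecutive components of the tower, the body map counting as one, and comes from the failure of $U_\la$ to be equivariant. If the $\rho_j$ alternate in sign, each bubble drags the next one with it. The system then has an unstable solution with $y_j\approx jy_1$.

The main new estimate is Proposition \ref{prop:decay}, which quantifies the shielding: $\bar\pa u$ decreases by a factor of almost $\la_1$ across each bubble. After preparations in \S\ref{sec:setup}, we prove it in \S\ref{sec:barriers}, together with the collapse of $\la_1$. We justify the above system in \S\ref{sec:inner} and compute the rate in \S\ref{sec:rate}.

Several tools are borrowed. The uniform bound for $\bar\pa u$ comes from the split Bochner formula of Liu--Yang \cite{LiuYang} and Song--Waldron \cite{SW}. In the equivariant setting, $\bar\pa u$ is used as the main unknown in \cite{GGT}, and a subsolution is used to force blow-up in \cite{CDY}. Corrected modulation parameters and topological shooting are standard in multi-soliton constructions, compare \cite{CMM,RS2,Jendrej}. The case $j=1$ of \eqref{eq:rates} is the one-bubble rate predicted in \cite{BHK} and obtained in \cite{RS1,DdPW}.

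\subsection*{AI Statement} This paper was written by an AI system.

\section{Almost-holomorphic flows near a bubble tower}\label{sec:setup}

We write $z=re^{i\theta}$ and $x=\log r$. Discs $\D_R$, derivatives and integrals refer to the metric $|dz|^2$, and $\ip fh=\re\int f\bar h$. A function \emph{has mode $m$} if it is of the form $f(r)e^{im\theta}$, and $f_m(r)$ denotes the $m$-th Fourier coefficient of a function $f$. We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

With $y_j$ and $\rho_j$ as above, set
$$\ell=\la_1,\qquad L=y_1=|\log\ell|,\qquad \rh=r+|\la_n|,\qquad \zeta_j=\log\frac{(j-1)|\rho_{j-1}|}{2jL|\rho_j|}\quad(2\le j\le n).$$
We call $\la$ \emph{admissible} if $\ell\le2\ell_0$, each $\rho_j$ has sign $(-1)^{j-1}$, and each $|\zeta_j|\le1$. In this case $|\rho_j|$ is comparable to $\ell L^{1-j}$, and $\ell^jL^{-C}\le|\la_j|\le\ell^j$.

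We use small constants $\eps,r_*,t_0$ that depend only on $n$. After these we choose $\de>0$ small, and finally $\ell_0>0$ small. The symbols $\ls$, $\sim$ and $O(\cdot)$ involve constants depending only on $n$ and on the number of derivatives taken. We write $f\lss h$, or $f=O^*(h)$, if $|f|\ls\ell^{-C\eps}h$ with $C$ independent of $\eps$. Thus $\lss$ absorbs powers of $L$. A term $o(1)$ tends to zero with $\ell$, uniformly in all other variables once $\de$ is fixed.

Define
$$H=|P|^2+|Q|^2,\quad H_0=\sum_j|p_j|^2,\quad e_j=\frac{|p_j|^2}{H_0},\quad V_j=(-1)^j\frac{p_jp_{j+1}}H,\quad W_j=(-1)^j\frac{p_jp_{j+1}}{H_0}.$$
As $|p_{j+1}/p_j|=|\la_j|/r$, the radial function $e_j$ is close to $1$ for $|\la_j|\ll r\ll|\la_{j-1}|$. The function $W_j$ has mode $2(n-j)+1$. We also need the one-forms
$$\eta=\frac{Q\,dP-P\,dQ}H,\qquad \om=-\frac{2\im(\bar P\,dP+\bar Q\,dQ)}H$$
in the variables $(z,y)$. Their values on $\pa_z$, $\pa_{y_k}$ and $\pa_t$ carry the subscripts $z$, $k$ and $t$.

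\begin{lemma}\label{lem:model}
For admissible $\la$ we have on $\D_2$
\begin{gather}
H/H_0=1+2\cos2\theta\,\textstyle\sum_{j=1}^n\rho_je_j+O(\ell^4)=1+O(\ell),\label{eq:H}\\
z\eta_z=\textstyle\sum_{j=0}^n(1+O(\ell^2))V_j,\qquad \eta_k=V_k+\sum_{j=0}^nO(\ell^2)V_j,\label{eq:eta}\\
|W_j|\le\min\Bigl(\frac r{|\la_j|},\frac{|\la_j|}r\Bigr),\qquad |W_j|\le\frac{|\la_j|\la_{j-1}^2}{r^3}\quad(j\ge1),\qquad |W_0|\le\frac{r^3}{\ell^2},\label{eq:W}\\
|\om_k|\ls\ell,\qquad|\om_k|+|\eta_k|\ls|\la_k|/\rh,\qquad \rh|\om_z|\ls1,\qquad\rh|\eta_z|\ls\min(1,\rh+\ell/\rh).\label{eq:forms}
\end{gather}
The coefficients in \eqref{eq:eta} do not depend on $z$. Up to constants, the bounds persist when $\pa_{y_k}$ is applied, and also when $\rh\na$ is applied if $r$ is replaced by $\rh$ on the right.
\end{lemma}

\begin{proof}
We have $p_{j-m}\bar p_{j+m}=c|p_j|^2e^{2im\theta}$, where $c=\rho_j$ for $m=1$ and $c=O(\ell^4)$ for $m\ge2$. This gives \eqref{eq:H}. Next, $z\pa_zp_j=(n+1-j)p_j$, while $\pa_{y_k}p_j$ equals $-p_j$ for $j>k$ and vanishes otherwise. Since $p_{j-m}p_{j+1+m}=O(\ell^2)p_jp_{j+1}$ for $m\ge1$, we get \eqref{eq:eta}. The bounds \eqref{eq:W} follow from $|W_j|=e_j|\la_j|/r=e_{j+1}r/|\la_j|$.

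The terms $|p_j|^2$ do not contribute to $\om_k$, so $|\om_k|\ls\ell$. For $j>k$ we have $|p_j|\ls H_0^{1/2}|\la_k|/\rh$, which gives the second bound in \eqref{eq:forms}. The last bound follows from \eqref{eq:eta} and \eqref{eq:W}. All these estimates hold monomial by monomial, and $H_0(\rh)\sim H_0(r)$. This gives the statements about derivatives, including the bound for $\om_z=i\pa_z\log H$.
\end{proof}

We write a map $u$ near $U_\la$ in terms of a small complex function $g$ as
\begin{equation}\label{eq:ansatz}
u=\frac{\psi_1}{\psi_2},\qquad\psi=\frac{\mathbf M}{\sqrt{1+|g|^2}}\begin{pmatrix}g\\1\end{pmatrix},\qquad\mathbf M=\frac1{\sqrt H}\begin{pmatrix}\bar Q&P\\-\bar P&Q\end{pmatrix}\in SU(2).
\end{equation}
Then $|g|=\tan\frac12\operatorname{dist}(u,U_\la)$. The unit vector $\psi$ trivialises $u^*TS^2$. In this trivialisation $du$ is $\Theta=\psi_2d\psi_1-\psi_1d\psi_2$, with $|du|=2|\Theta|$, and the pull-back connection is $D=d+iA$, where $iA=-2\psi^*d\psi$. Since $\mathbf M^{-1}d\mathbf M$ has rows $(i\om/2,\eta)$ and $(-\bar\eta,-i\om/2)$, we find
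\begin{equation}\label{eq:ThetaA}
\Theta=\frac{dg+\eta+i\om g+\bar\eta g^2}{1+|g|^2},\qquad A-\om=-\frac{2\om|g|^2+2\im(\bar g\,dg)+4\im(\eta\bar g)}{1+|g|^2}.
\end{equation}
Our main unknown is $\beta=\Theta(\pa_{\zb})$. Along the flow,
\begin{equation}\label{eq:flow}
\Theta_t=\mu D_z\beta,\qquad D_t\beta=D_{\zb}(\mu D_z\beta).
\end{equation}

The connection $D^U=d+i\om$ satisfies $D^U_z=\pa_z-\pa_z\log H$ and $D^U_{\zb}=\pa_{\zb}+\pa_{\zb}\log H$. We define $D^0_z$ and $D^0_{\zb}$ by the same formulas with $H_0$ in place of $H$. Then $D^U_{\zb}V_j=0$ and $D^0_{\zb}W_j=0$, and for both connections the formal adjoint of the $z$-derivative is minus the $\zb$-derivative. Put
$$a=\pa_x\log H_0=\sum_j2(n+1-j)e_j,$$
and note that $a_x\ge0$. On functions of mode $m$,
\begin{equation}\label{eq:modes}
D^0_z=\frac{e^{-i\theta}}{2r}(\pa_x+m-a),\qquad D^0_{\zb}=\frac{e^{i\theta}}{2r}(\pa_x-m+a),\qquad4r^2D^0_{\zb}D^0_z=\pa_x^2-(m-a)^2-a_x.
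\end{equation}
As $\eta(\pa_{\zb})=0$, the first formula in \eqref{eq:ThetaA} gives
\begin{equation}\label{eq:dbar}
D^0_{\zb}g=(1+|g|^2)\beta-g\,\pa_{\zb}\log(H/H_0)-\overline{\eta_z}\,g^2.
\end{equation}

All our maps satisfy $u(-z)=-u(z)$ and $u(\zb)=\overline{u(z)}$, and the flow preserves these symmetries. Consequently $g$ is odd, $\beta$ is even, and both have real Fourier coefficients.

\begin{lemma}\label{lem:linear}
Let $2\ell\le R\le1$. Let $f\in C^1(\overline{\D}_R)$ be odd with real Fourier coefficients, and suppose that $|D^0_{\zb}f|\le K_1$ on $\D_R$ and $|f|\le K_2R$ on $\pa\D_R$. Then there are real numbers $c_0,\dots,c_n$ with $|c_0|\ls K_1+K_2$ and
$$\Bigl|f-\sum_{j=0}^nc_jW_j\Bigr|\ls K_1r\log\frac{eR}r+(K_1+K_2)\frac{r^3}{R^2}.$$
\end{lemma}

\begin{proof}
For $v\in\D_R$ let $k(v)$ be the degree of a monomial $p_j$ for which $|p_j(v)|$ is largest. Then $H_0(v)|z/v|^{2k(v)}\ls|p_j(z)|^2\le H_0(z)$ for all $z$. The function $h=\pa_{\zb}(H_0f)$ is even and $|h|\le K_1H_0$. Hence
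$$\tilde f(z)=\frac1\pi\int_{\D_R}h(v)\Bigl(\frac zv\Bigr)^{2k(v)}\frac{d^2v}{z-v}=\frac1\pi\int_{\D_R}h(v)\Bigl(\frac zv\Bigr)^{2k(v)}\frac{z\,d^2v}{z^2-v^2}$$
satisfies $\pa_{\zb}\tilde f=h$ and $|\tilde f|\ls K_1H_0\,r\log(eR/r)$. The function $H_0f-\tilde f$ is holomorphic and odd, has real Taylor coefficients, and is $O((K_1+K_2)R^{2n+1})$ on $\pa\D_R$. Its Taylor polynomial of degree $2n+1$ has the form $H_0\sum c_jW_j$, with $|c_0|\ls K_1+K_2$. The remainder is $O((K_1+K_2)r^{2n+3}R^{-2})$, and $r^{2n}\le H_0$.
\end{proof}

We now describe the initial data. They depend on a parameter $X^0=(\xi,\zeta_2,\dots,\zeta_n)\in[-\frac12,\frac12]^n$. Let $\la(0)$ be the admissible scales with $\ell=\ell_0$ and these values of $\zeta_j$. Define $u(0)$ by \eqref{eq:ansatz} with
$$g(0)=\chi(r)\Bigl(\xi\ell^{1/8}W_0-\de\,e^{i(2n-1)\theta}\,\frac{2r^{2n-1}}{H_0(r)}\int_0^r\bigl(1-\chi(4v/\ell)\bigr)\frac{H_0(v)}{v^{2n-1}}\,dv\Bigr).$$
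This is a smooth map that equals $U_\la$ for $r\ge2$. Since $H_0\sim r^{2n}$ for $\ell/4\le r\le2$, we have $|g(0)|\ls\de r$, and $|g(0)|\ls\de r^3/\ell^2$ for $r\le\ell/4$. From \eqref{eq:modes}, \eqref{eq:dbar} and Lemma \ref{lem:model} we obtain
\begin{equation}\label{eq:beta0}
\beta(0)=-\de\bigl(1-\chi(4r/\ell)\bigr)e^{2in\theta}+O(\de\rh)\qquad\text{on }\D_1,
\end{equation}
with the same error after applying powers of $\rh\na$. Also $|\beta(0)|\ls\de$ on $\D_2$, so $E(u(0))=4\pi(n+1)+O(\de^2)$.

Let $u$ be the solution with these data. We determine $\la(t)$ by the conditions
\begin{equation}\label{eq:gauge}
\ip g{Z_1}=c_*\ell,\qquad\ip g{Z_j}=0\quad(2\le j\le n),\qquad\text{where }Z_j=\la_j^{-2}\chi(r/|\la_j|)W_j .
\end{equation}
The constant $c_*=O(\de)$ is chosen so that the first condition holds at $t=0$. The others hold at $t=0$ because the modes differ. Note that $\ip{W_k}{Z_j}=0$ for $k\ne j$ and $\ip{W_j}{Z_j}\sim1$. As $\la_0=1$ is kept fixed, we also have to follow the quantity
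$$\alpha=g_{2n+1}(r_0)/r_0,\qquad r_0=\ell^{1/2},$$
which measures the error in the slope of the body map. Initially $\alpha=(1+O(\ell))\xi\ell^{1/8}$. Fix $K=K(n)\ge1$ such that $\rh|dU_\la|\le K/2$ on $\D_1$ for all admissible $\la$.

\begin{defn}
The solution is \emph{controlled} on $[0,t_1]\subset[0,t_0]$ if it is smooth there and has the form \eqref{eq:ansatz} on $\D_2$, for a smooth admissible path $\la(t)$ satisfying \eqref{eq:gauge}, with
$$|\alpha|\le\ell^{1/8},\qquad|y'|\le\ell^{-3/2},\qquad\text{and}\qquad|g|\le\de^{1/2}r\log(e/r),\quad\rh|du|\le K\quad\text{on }\D_1 .$$
\end{defn}

Until Proposition \ref{prop:shoot} we assume that $u$ is controlled. We write $[\beta]=\sum_{k\le2}\rh^k|\na^k\beta|$.

\begin{prop}\label{prop:basic}
We have $|\ell'|\ls\de$, and on $\D_1$, for each $k\ge0$,
\begin{equation}\label{eq:basic}
\rh^k|\na^k\beta|\ls\de,\qquad|g|\ls\de r\log(e/r),\qquad\rh^k|\na^kg|\ls\de\rh\log(e/\rh).
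\end{equation}
Moreover,
\begin{gather}
\ip{W_j}{Z_j}\,y_j'=\ip{(1+|g|^2)\Theta_t}{Z_j}+O(\ell L|y'|),\label{eq:mod}\\
4\pa_t\beta=4D^0_{\zb}D^0_z\beta+\EE,\qquad\rh^2|\EE|\ls(\ell+r^2)\log^2(e/\rh)\,[\beta].\label{eq:betaeq}
\end{gather}
\end{prop}

\begin{proof}
As $\Sigma$ has nonnegative curvature, the antiholomorphic energy density satisfies $(\pa_t-\Delta_\Sigma)e_{\bar\pa}\le2e_{\bar\pa}^2$; see \cite{LiuYang,SW} or \cite[\S2.2]{HLS}. The maximum principle gives $e_{\bar\pa}\ls\de^2$, so $|\beta|\ls\de$.

The initial maps have bounded energy and are uniformly smooth on $\{r\ge1/8\}$. By the local energy inequality and $\eps$-regularity \cite{Struwe}, all derivatives of $u$ are therefore bounded on $\{r\ge1/4\}$ if $t_0$ is small.

For $z\in\D_1$ consider the backward parabolic cylinder of radius $\rh/2$ at $(z,t)$, truncated at time $0$. On it we have $|du|\ls1/\rh$. This is clear if $r\ge\ell$. If $r\le\ell$, it holds because the bound on $y'$ makes all the scales almost constant on the cylinder. Parabolic regularity gives $\rh^k|\na^ku|\ls1$. The second equation in \eqref{eq:flow} is then a linear parabolic system for $\bar\pa u$, whose coefficients are bounded with all derivatives after rescaling. It follows that:
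\begin{itemize}
\item[($*$)] $\rh^k|\na^k\beta(z,t)|$ is bounded by a constant times the largest $L^2$-mean of $\beta$ over a time slice of the cylinder, plus a scale-invariant $C^{k+2}$-norm of $\beta(0)$ on the initial slice if the cylinder reaches time $0$.
\end{itemize}
This proves the first bound in \eqref{eq:basic}, and in the same way $|\Theta_t|\ls\de/\rh$ on $\D_2$. Integrating in time gives $|g|\ls\de+\ell_0\ls\de$ for $1/2\le r\le2$.

By \eqref{eq:dbar} we have $|D^0_{\zb}g|\ls\de$ on $\D_1$, so Lemma \ref{lem:linear} applies with $R=1$. Pairing its conclusion with $Z_j$ and using \eqref{eq:gauge} gives $|c_j|\ls\de L|\la_j|$ for $j\ge1$. Hence $|c_jW_j|\ls\de L\min(r,\ell^2/r)\ls\de r\log(e/r)$, which proves the second bound in \eqref{eq:basic}. The third follows from interior elliptic estimates for \eqref{eq:dbar}.

Now differentiate \eqref{eq:gauge} and substitute
\begin{equation}\label{eq:gt}
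\pa_tg=(1+|g|^2)\Theta_t-\eta_t-i\om_tg-\bar\eta_tg^2 .
\end{equation}
Since $\eta_k=W_k+O(\ell)$, and $|g|\ls\ell L$ on the support of $Z_j$, we get \eqref{eq:mod}. For $j=1$ this yields $|y_1'|\ls\de/\ell$, that is, $|\ell'|\ls\de$.

From this, the bound $|y'|\le\ell^{-3/2}$ and \eqref{eq:forms} we obtain $|\eta_t|\ls1/\rh$ and $|\om_t|\ls1+\ell^{1/2}/\rh$. Thus $|\pa_tg|\ls1/\rh$. By \eqref{eq:ThetaA}, \eqref{eq:forms} and \eqref{eq:basic},
\begin{equation}\label{eq:Aerr}
\rh|A_z-\om_z|+\rh^2|\na(A_z-\om_z)|+\rh^2|A_t|\ls(\ell+r^2)\log^2(e/\rh).
\end{equation}
Together with \eqref{eq:H} and $\mu=1+O(r^2)$, this turns \eqref{eq:flow} into \eqref{eq:betaeq}.
\end{proof}

\section{Decay across bubbles and collapse of the outermost scale}\label{sec:barriers}

Let $\beta^\perp$ be $\beta$ with its mode $2n$ removed.

\begin{prop}\label{prop:decay}
The $L^2$-mean of $\beta^\perp$ over $\pa\D_r$ is $O^*(r+\ell)$ for $r\le r_*$. Moreover,
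\begin{equation}\label{eq:decay}
[\beta]\lss\ell^{k-1}\quad\text{for }r\le\ell^{k-1/2},\qquad k=1,\dots,n,
\end{equation}
and $|y'|\lss\ell^{-1}$.
\end{prop}

\begin{proof}
For a set $\mathcal M$ of even integers put $N=(\sum_{m\in\mathcal M}\beta_m^2)^{1/2}$ and $\Pi=\min_{m\in\mathcal M}(m-a)^2$. By \eqref{eq:modes}, \eqref{eq:betaeq} and Kato's inequality,
\begin{equation}\label{eq:N}
4r^2N_t-N_{xx}+\Pi N\le r^2\sup_{\pa\D_r}|\EE|\qquad\text{where }N>0 .
\end{equation}
We compare $N$ with strict supersolutions $h$. Put $\eps'=\eps/(2n+2)$, and for $\gamma\in[1,2)$ define the $C^1$ function
$$\varphi_\gamma(s)=2-s^{\eps'}\quad(s\le1),\qquad\varphi_\gamma(s)=c_+s^\gamma+c_-s^{-\gamma}\quad(s\ge1),\qquad c_\pm=\tfrac12(1\mp\eps'/\gamma).$$
If $s=r/\nu$ with $\nu\le1$, then, since $|\la_n|\ge\ell^{n+1}$,
\begin{equation}\label{eq:phi}
(\Pi-\pa_x^2)\varphi_\gamma\gtrsim s^{\eps'}\ge\ell^{\eps/2}r^2/\rh^2\quad(s<1),\qquad(\Pi-\pa_x^2)\varphi_\gamma=(\Pi-\gamma^2)\varphi_\gamma\quad(s>1).
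\end{equation}
When $h$ is a multiple of $\varphi_\gamma$, the function $N-h$ cannot attain its maximum at $r=0$, because $N$ is Lipschitz in $r$. At $s=1$ one uses one-sided second derivatives.

\textbf{Step 1.} Let $\mathcal M=2\mathbb Z\setminus\{2n\}$, $\nu=\ell^{1-\eps}$ and $h=\nu\varphi_1(r/\nu)\sim r+\nu$ on $\{r\le r_*\}$. For small $\de$ we have $N<h$ at $r=r_*$, and also at $t=0$ by \eqref{eq:beta0}.

For $\nu\le r\le r_*$ we have $|a-2n|\ls r^2+\ell^2/r^2$, so $\Pi\ge3$ and $(\Pi-\pa_x^2)h\gtrsim r$. This dominates both $r^2|\EE|\ls\de r$ and $r^2|h_t|\ls r\nu^2/\ell$. For $r\le\nu$, the lower bound \eqref{eq:phi} dominates both $r^2|\EE|\ls\ell L^2r^2/\rh^2$ and $r^2|h_t|\ls s^2\nu^3/\ell$. Hence $N\le h$, which is the first assertion.

\textbf{Step 2.} We prove \eqref{eq:decay} by induction. The case $k=1$ is \eqref{eq:basic}. Suppose that $k\le n-1$ and that $[\beta]\le M:=\ell^{k-1-C\eps}$ for $r\le R:=\ell^{k-1/2}$, where $C\geq 0$. In this region
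$$r^2|\EE|\ls M\ell L^2r^2/\rh^2.$$
Let $\gamma=2-\eps$ and $m=2(n+1-k)$. Across the $k$-th bubble $a$ increases from $m-2$ to $m$. So mode $m$ is damped inside this bubble, and all other modes are damped just outside it.

First take $\mathcal M=\{m\}$, and on $\{r\le\ell^{k+\eps}\}$ set
$$h=2M\bigl((r/\ell^{k+\eps})^\gamma+\ell^{1-\eps}\bigr).$$
Here $a\le m-2+o(1)$, so $(\Pi-\pa_x^2)h\ge\eps h$. This dominates $r^2|\EE|$ and $r^2|h_t|\ls\ell h$. We have $N=0$ at $r=0$ and $N<h$ on the outer boundary. At $t=0$ we have $N\ls\de\ell^k$ by \eqref{eq:beta0}, so $N<h$ there too. Hence $N\le h$.

Next take $\mathcal M=2\mathbb Z\setminus\{m\}$. If $k=1$ we use Step 1. If $k\ge2$, put $\nu=\ell^{k-\eps}$ and
$$h=3M(\nu/R)^\gamma\varphi_\gamma(r/\nu)\qquad\text{on }\{r\le R\},$$
and note that $\ell^{1-2\eps}\le(\nu/R)^\gamma\le\ell^{1-3\eps}$. For $\nu\le r\le R$ we have $a=m+o(1)$, so $\Pi\ge4-o(1)$. By \eqref{eq:phi}, $(\Pi-\pa_x^2)h$ again dominates $r^2|\EE|$ and $r^2|h_t|\ls r^2h/\ell$ throughout $\{r\le R\}$. We have $N<h$ at $r=R$. The same is true at $t=0$, where $N\ls\de\rh$ and $h\gtrsim r+\nu$. Hence $N\le h$.

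These two bounds show that the $L^2$-mean of $\beta$ over $\pa\D_r$ is $O^*(M\ell)$ for $r\le4\ell^{k+1/2}$. By ($*$) and \eqref{eq:beta0}, we obtain \eqref{eq:decay} for $k+1$.

Finally, \eqref{eq:decay} gives $|\Theta_t|\lss\ell^{j-1}/\rh$ on the support of $Z_j$. So \eqref{eq:mod} yields $|y'|\lss\ell^{-1}$.
\end{proof}

The remaining mode $b:=-\beta_{2n}$ drives the collapse. From now on $s=r/\ell$. For $\ell^{3/2}\le r\le1$, all $e_j$ other than $e_1$ and $e_2$ are $O(\ell+r^2)$, and so
$$(2n-a)^2+a_x=\frac4{1+s^2}+O(\ell+r^2).$$
As $\ell\le r^{2/3}$ in this range, \eqref{eq:betaeq} gives
\begin{equation}\label{eq:b}
4b_t=\LL b+O(\de r^{-3/2})\quad\text{for }\ell^{3/2}\le r\le1,\qquad\text{where }\LL=\Delta-\frac4{r^2(1+s^2)} .
\end{equation}
The radial kernel of $\LL$ is spanned by the positive functions
$$B_0=(1+s^{-2})\log(1+s^2)-1,\qquad B_1=1+s^{-2}.$$

\begin{prop}\label{prop:collapse}
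There are a constant $q$ and a smooth function $w\ge0$, $w\not\equiv0$, supported in $[1,2]$, such that
\begin{equation}\label{eq:ellprime}
\ell'=-\ell^{-2}\int b\,w(s)+O(\ell^{1/2})\qquad\text{and}\qquad-\ell'\gtrsim\de L^{-q-1}.
\end{equation}
Moreover, $b>0$ for $\ell\le r\le r_*$, and $b\gtrsim\de|\log r|^{-q}$ for $\ell^{3/4}\le r\le r_*$.
\end{prop}

\begin{proof}
By \eqref{eq:mod}, \eqref{eq:Aerr} and Proposition \ref{prop:decay},
$$\ip{W_1}{Z_1}y_1'=\ip{D^0_z\beta}{Z_1}+O^*(1)=-\ip\beta{D^0_{\zb}Z_1}+O^*(1).$$
We have $D^0_{\zb}Z_1=\frac12\ell^{-3}|\chi'(s)||W_1|e^{2in\theta}$, and $|W_1|=s/(1+s^2)+O(\ell)$ for $s\le2$. This gives the first formula, with $w$ a positive multiple of $|\chi'(s)|s/(1+s^2)$.

We now bound $b$ from below. Let $B=\frac12(B_0-cB_1)$, with $c>0$ chosen so that $B(3/4)=0$. Then $B_x\sim1+s^{-2}$, $B\ge-Cs^{-2}$, and $B=\log s+O(1)$ for $s\ge1$. Let $\vartheta\le1/4$ be smooth and nondecreasing, with $\vartheta(v)=v$ for $v\le1/8$ and $\vartheta$ constant for $v\ge1/4$. On $\{\ell^{3/2}\le r\le r_*\}$ put
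$$\underline b=\de F\,\vartheta(B/L),\qquad F=|x|^{-q}.$$
Note that $F_x=qF/|x|$ and $F_{xx}=q(q+1)F/x^2$.

Where $B\le L/8$ we have $|x|\sim L$ and
$$r^2\LL\underline b=\de L^{-1}(2F_xB_x+F_{xx}B)\gtrsim\de Fx^{-2}(1+s^{-2}).$$
Where $B\ge L/8$ we have $|x|\le L$, $\vartheta\ge1/8$, $s^{-2}\ls\ell^{1/4}$ and $\pa_x^2\vartheta(B/L)\ge-CL^{-2}$. Hence $r^2\LL\underline b\ge\de Fx^{-2}(q^2/8-C)$ there, with $C$ independent of $q$. We fix $q$ so large that the last factor is at least $1$.

The derivative $\underline b_t$ vanishes unless $r\ls\ell^{3/4}$, and so $r^2|\underline b_t|\ls\de F\ell^{1/2}(1+s^{-2})$. Altogether,
$$r^2(\LL\underline b-4\underline b_t)\gtrsim\de|\log r|^{-q-2}.$$
If $r_*$ is small, $\underline b$ is therefore a strict subsolution of \eqref{eq:b}.

It remains to check the parabolic boundary. At $t=0$ we use \eqref{eq:beta0}. For $s\ge1/2$ it gives $b\ge\de/2>\underline b$. For $s\le1/2$ it gives $b\ge-C\de\ell$, while $-\underline b\gtrsim\de L^{-q-1}$. At $r=r_*$ we have $b\ge\de/2-C\de t_0r_*^{-2}>\underline b$ if $t_0$ is small. At $r=\ell^{3/2}$ we have $|b|\ls\de$ and $-\underline b\gtrsim\de\ell^{-1}L^{-q-1}$.

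Hence $b\ge\underline b$. In particular $b\gtrsim\de L^{-q-1}$ on the support of $w$, and all the claims follow.
\end{proof}

\section{Evolution of the inner scales}\label{sec:inner}

In this section we work on $\D_{2r_0}$. By Proposition \ref{prop:decay} and \eqref{eq:forms} we have $|\om_t|\lss1$. By \eqref{eq:ThetaA} we have $i(A_z-\om_z)=-2\eta_z\bar g+O^*(\rh)$. So \eqref{eq:gt} becomes
\begin{equation}\label{eq:geq}
\pa_tg+\eta_t=D^U_z\beta-2\eta_z\bar g\beta+O^*(\rh).
\end{equation}
Let $g^\perp$ be $g$ with its mode $2n-1$ removed.

\begin{lemma}\label{lem:perp}
On $\D_{2r_0}$ we have $|\beta^\perp|\lss\ell^{1/8}$ and $|g^\perp|\lss\ell^{1/8}\rh$. Moreover, $|\alpha'|\lss\ell^{-3/4}$.
\end{lemma}

\begin{proof}
Interpolating on circles between Proposition \ref{prop:decay} and $|\pa_\theta\beta^\perp|\ls1$ gives $|\beta^\perp|\lss(r+\ell)^{1/2}$. By \eqref{eq:dbar} and \eqref{eq:modes},
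\begin{equation}\label{eq:dbarperp}
D^0_{\zb}g^\perp=\beta^\perp+O^*(\ell+r^2).
\end{equation}
Apply Lemma \ref{lem:linear} with $R=\ell^{1/4}$, $K_1\lss\ell^{1/8}$ and $K_2\ls L$. On $\D_{2r_0}$ we get $g^\perp=\sum c_jW_j+O^*(\ell^{1/8}\rh)$. Since $\ip{g^\perp}{Z_j}=0$, we have $|c_j|\lss\ell^{1/8}|\la_j|$ for $j\ge1$. Since $|\alpha|\le\ell^{1/8}$, we have $|c_0|\lss\ell^{1/8}$. The bound for $g^\perp$ now follows from \eqref{eq:W}.

For $r\sim r_0$ we have $|\beta_{2n+2}|\lss\ell^{1/2}$ and $|\pa_x^2\beta_{2n+2}|\ls1$, hence $|\pa_x\beta_{2n+2}|\lss\ell^{1/4}$. In the same region, \eqref{eq:geq} and Lemma \ref{lem:model} give
$$\pa_tg=D^0_z\beta-y_1'W_1+O^*(r_0).$$
As $W_1$ has mode $2n-1$, it follows that $|\pa_tg_{2n+1}|\lss\ell^{1/4}/r_0$. Also $a=2n+O(\ell)$ there, so \eqref{eq:dbarperp} gives $|\pa_x(g_{2n+1}/r)|\lss\ell^{1/2}$. Since $|r_0'/r_0|\ls\ell^{-1}$, we conclude that $|\alpha'|\lss\ell^{-3/4}$.
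\end{proof}

\begin{prop}\label{prop:ode}
There are functions $\tilde y_j=y_j+o(1)$, $2\le j\le n$, depending smoothly on $(u(t),y(t))$, such that
$$\frac{d\tilde y_j}{dy_1}=j\exp(\zeta_2+\dots+\zeta_j)+o(1).$$
\end{prop}

\begin{proof}
Put $\chi_0=\chi(r/r_0)$. For $2\le j\le n$ and $1\le k\le n$ let
$$Y_j=\la_j^{-2}\chi_0V_j,\qquad\Gamma_{jk}=\ip{\eta_k}{Y_j}.$$
By \eqref{eq:W},
\begin{equation}\label{eq:Y}
\int|Y_j|\lss\ell^{-1},\qquad\int\rh|Y_j|\lss\ell^{j-2},\qquad\la_j^{-2}\int_{\D_1\setminus\D_R}|V_j|\lss\ell^{j-2}/R .
\end{equation}
The first two bounds also hold for $\pa_{y_k}Y_j$.

\textbf{Claim 1.} We have
\begin{equation}\label{eq:claim1}
\ip g{Y_j}=O^*(\ell^{1/8}),\qquad\frac d{dt}\ip g{Y_j}+\sum_{k=1}^n\Gamma_{jk}y_k'=O^*(\ell^{-7/8}).
\end{equation}

Pair \eqref{eq:geq} with $Y_j$ and use $D^U_{\zb}V_j=0$. The left side of the second formula then equals
\begin{equation}\label{eq:three}
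\ip g{\pa_tY_j}-\la_j^{-2}\ip\beta{V_j\,\pa_{\zb}\chi_0}-2\ip{\eta_z\bar g\beta}{Y_j}+O^*(1).
\end{equation}
Recall that $|g|\lss\rh$, $|\eta_zg|\lss1$ and $|y'|\lss\ell^{-1}$.

Suppose that $j\ge3$. Then \eqref{eq:Y} shows that $\ip g{Y_j}=O^*(\ell)$ and that the first two terms of \eqref{eq:three} are $O^*(1)$. We split the third term at $r=\ell^{3/2}$, and use $|\beta|\lss\ell$ on the inner part. This shows that it is $O^*(\ell^{-1/2})$.

Suppose that $j=2$. Now \eqref{eq:Y} only gives $O^*(1)$ for $\ip g{Y_2}$ and $O^*(\ell^{-1})$ for the three terms, so we need a cancellation. Replace $g$, $\beta$, $V_2$ and $\eta_z$ by
$$g-g^\perp,\qquad\beta-\beta^\perp,\qquad W_2,\qquad W_1/z.$$
These have modes $2n-1$, $2n$, $2n-3$ and $2n-2$. All four pairings then vanish, since in each of them the modes of the two factors differ by $2$. By Lemma \ref{lem:perp} and \eqref{eq:H}, the errors made in the first three replacements are smaller than the above bounds by a factor $\ell^{1/8}$. The same is true of the last replacement, because
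$$\rh|\eta_z-W_1/z|\ls\ell^{1/2}+\ell^2/\rh\qquad\text{and}\qquad\int\ell^2\rh^{-1}|Y_2|\lss1.$$
This proves Claim 1.

\textbf{Claim 2.} We have $|\Gamma_{jk}|+|\pa_y\Gamma_{jk}|\lss1$, and
\begin{equation}\label{eq:claim2}
\frac{\Gamma_{jj}}{2\pi L}=1+o(1),\qquad\frac{\Gamma_{j,j-1}}{2\pi L}=-\frac j{j-1}e^{\zeta_j}+o(1),\qquad\Gamma_{jk}=o(1)\quad\text{otherwise}.
\end{equation}

By \eqref{eq:W} and \eqref{eq:Y} we have $\int|V_k||Y_j|\lss1$ for $0\le k\le n$ with $k\ne j-1$, and $\int|V_{j-1}||Y_j|\lss\ell^{-1}$. By \eqref{eq:eta} we may thus replace $\eta_k$ by $V_k$, with an error $O^*(\ell)$. For $k\ne j$ the functions $W_k$ and $W_j$ have different modes, so by \eqref{eq:H} the pairing $\ip{V_k}{Y_j}$ gains a factor $\ell$. The same argument applies to the $y$-derivatives. This proves the upper bounds and the last formula in \eqref{eq:claim2}. Next,
$$\ip{V_j}{Y_j}=(1+O(\ell))\int\chi_0\,e_j^2\,r^{-2}=2\pi\bigl|\log|\rho_j|\bigr|+O(1),$$
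which gives the first formula.

For the second, \eqref{eq:H} gives
$$V_{j-1}\bar V_j=-\rho_je_j^2e^{2i\theta}\frac{H_0^2}{H^2}=-\rho_je_j^2e^{2i\theta}\Bigl(1-4\cos2\theta\sum_k\rho_ke_k+O(\ell^2)\Bigr).$$
Since $\int e_j^2\ls\la_{j-1}^2$, we obtain
$$\ip{V_{j-1}}{Y_j}=2\sum_{k=1}^n\frac{\rho_k}{\rho_j}\,\la_{j-1}^{-2}\int\chi_0\,e_j^2e_k+O^*(\ell).$$
The terms with $k>j$ are $O^*(\ell^2)$, because $e_k\le\min(1,\la_j^2/r^2)$. So are those with $k\le j-2$, because $e_k\le r^2/\la_{j-2}^2$. In the variable $v=r^2/\la_{j-1}^2$ we have $e_j\to1/(1+v)$ and $e_{j-1}\to v/(1+v)$. By dominated convergence, $\la_{j-1}^{-2}\int\chi_0e_j^2e_k\to\pi/2$ for $k=j-1$ and $k=j$. As $\rho_{j-1}/\rho_j=-2L\frac j{j-1}e^{\zeta_j}$, Claim 2 follows.

By \eqref{eq:claim2}, the matrix $\hat\Gamma=(\Gamma_{jk})_{j,k\ge2}$ has an inverse of size $O(1/L)$. Set $\tilde y_1=y_1$ and
$$\tilde y_j=y_j+\sum_{k\ge2}(\hat\Gamma^{-1})_{jk}\ip g{Y_k}\qquad(j\ge2).$$
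The two claims give $\tilde y_j-y_j=O^*(\ell^{1/8})$ and $\sum_k\Gamma_{jk}\tilde y_k'=O^*(\ell^{-7/8})$. The latter is $o(1)y_1'$, because $y_1'\gtrsim\de\ell^{-1}L^{-q-1}$ by \eqref{eq:ellprime}. Solving this linear system with the help of \eqref{eq:claim2} proves the proposition.
\end{proof}

\begin{prop}\label{prop:shoot}
For some choice of $X^0$ there is a time $T<t_0$ such that $u$ is controlled on every compact subinterval of $[0,T)$, and such that $\ell\to0$ and $\zeta_j\to0$ as $t\nearrow T$.
\end{prop}

\begin{proof}
With $y_0=0$ we have $\zeta_j=y_j-2y_{j-1}+y_{j-2}-\log y_1+\log\frac{j-1}{2j}$. Let $\tilde\zeta_j$ be the same expression in $\tilde y$, and put
$$X=(\ell^{-1/8}\alpha,\tilde\zeta_2,\dots,\tilde\zeta_n).$$
Then $X(0)=X^0+o(1)$. By Lemma \ref{lem:perp}, \eqref{eq:ellprime} and Proposition \ref{prop:ode},
$$\frac{dX}{dy_1}=\mathbf F(X)+o(1),\qquad\mathbf F_1=\frac{X_1}8,\qquad\mathbf F_j=v_j-2v_{j-1}+v_{j-2}\quad(j\ge2),$$
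where $v_0=0$, $v_1=1$ and $v_j=j\exp(X_2+\dots+X_j)$. We have $\mathbf F(0)=0$, and $d\mathbf F(0)$ is triangular with diagonal entries $\frac18,2,3,\dots,n$. Hence there are a Euclidean norm on $\R^n$ and a number $\varrho>0$, both depending only on $n$, such that
\begin{equation}\label{eq:out}
\frac d{dy_1}\|X\|^2\ge\tfrac1{10}\|X\|^2-o(1)\qquad\text{when }\|X\|\le3\varrho .
\end{equation}
We may assume that the ball of radius $3\varrho$ lies in $[-\frac12,\frac12]^n$. We take $\|X^0\|\le\varrho$.

We first show that control persists as long as $\|X\|\le2\varrho$. The computation that gave \eqref{eq:mod} shows that the $y$-derivative of the conditions \eqref{eq:gauge}, for fixed $u$, is $-\operatorname{diag}\ip{W_j}{Z_j}+O(\ell L)$. So the implicit function theorem continues $\la(t)$ uniquely, and continuously in $X^0$. At $t=0$ all the inequalities in the definition of control are strict; for $y'$ this follows from \eqref{eq:mod} and \eqref{eq:beta0}. They remain strict for the following reasons.
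\begin{itemize}
\item For $\alpha$ and $\zeta_j$ we use $\|X\|\le2\varrho$, and for $y'$ we use Proposition \ref{prop:decay}.
\item For $g$ and $du$ we use \eqref{eq:basic} and \eqref{eq:ThetaA}, as $\de$ is small.
\item By \eqref{eq:ellprime}, $\ell$ is decreasing and $t\ls\de^{-1}\ell_0|\log\ell_0|^{q+1}$, so $t\le t_0/2$.
\end{itemize}
While $\ell$ stays away from zero, $du$ and $y'$ are bounded and the flow continues smoothly. Thus either $\|X\|$ reaches $2\varrho$, or $\ell\to0$ at a time $T<t_0$ with $\|X\|<2\varrho$ throughout.

Suppose that the first alternative holds for every $X^0$. By \eqref{eq:out} the sphere $\|X\|=2\varrho$ is met transversally. The first point of contact therefore defines a continuous map from the ball $\{\|X^0\|\le\varrho\}$ to this sphere. If $\|X^0\|=\varrho$, then $\|X\|$ increases along the trajectory, again by \eqref{eq:out}. So the restriction of this map to the boundary is homotopic to the inclusion in $\R^n\setminus\{0\}$. This is impossible for a map that extends over the ball.

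Hence the second alternative holds for some $X^0$. Then $X$ stays bounded as $y_1\to\infty$, and \eqref{eq:out} forces $X\to0$.
\end{proof}

\section{The blow-up rate and proof of the main theorem}\label{sec:rate}

Let $u$ be the solution of Proposition \ref{prop:shoot}. Constants may now depend on $u$. We put
$$\tau=T-t,\qquad\si=|\log\tau|,\qquad G=(\pi\tau)^{-1}e^{-r^2/\tau},$$
so that $4G_t+\Delta G=0$. A dot denotes $d/d\si=\tau\,d/dt$.

\begin{prop}\label{prop:rate}
There is $\kappa>0$ such that $\ell=(\kappa+o(1))\,\tau/\si^2$.
\end{prop}

\begin{proof}
Since $L^{-q-1}\ls-\ell'\ls1$, we have $\tau\si^{-q-1}\ls\ell\ls\tau$. In particular
$$\Lambda:=\log(\tau/\ell^2)=\si+O(\log\si).$$
Replace $b$ by $\chi(2r)b$. Then $4b_t=\LL b+\EE_0$ on $\R^2\setminus\{0\}$, where $\min(1,s^2)|\EE_0|\ls r^{-3/2}$. This follows from \eqref{eq:b}, and from the bound $|\EE_0|\ls r^{-2}$ for $r\le\ell^{3/2}$.

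Let $S(s)$ be the multiple of
$$B_1(s)\int_0^sB_0(v)w(v)\,v\,dv+B_0(s)\int_s^\infty B_1(v)w(v)\,v\,dv$$
that equals $1+s^{-2}$ for $s\ge2$. Then $S=O(s^2)$ at $0$, and $\LL S=-c\,\ell^{-2}w(s)$ with $c>0$. For $\Omega=S$ or $\Omega=B_0$, integration by parts gives
\begin{equation}\label{eq:moment}
\frac d{dt}\int b\,\Omega\,G=\frac14\int b\,G\,\LL\Omega-\Bigl(\frac1\tau+\frac{\ell'}\ell\Bigr)\int b\,\Omega_x\,G+O(\tau^{-4/5}).
\end{equation}
The functions $S_x$, $\pa_xB_0-2S$ and $B_0-(2\log s-1)S$ are all $O\bigl((1+s)^{-2}\log(2+s)\bigr)$. Their integrals against $|b|G$ are therefore $O(\tau\si^2)$. Define
$$I=\int bSG,\qquad J=\int bB_0G-\Lambda I=\int bS\Bigl(\log\frac{r^2}\tau-1\Bigr)G+O(\tau\si^2).$$
Using \eqref{eq:ellprime} for $\Omega=S$, and $\Lambda'=-1/\tau-2\ell'/\ell$ for $\Omega=B_0$, we deduce from \eqref{eq:moment} that, for a constant $c_1>0$,
\begin{equation}\label{eq:IJ}
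\dot I=c_1\ell'+O(e^{-\si/5}),\qquad\Lambda\dot I+\dot J+I=O(e^{-\si/5}).
\end{equation}

We first determine $I$. By Proposition \ref{prop:collapse}, $I\gtrsim\si^{-q}$. On the set where $|\log(r^2/\tau)|\le(q+3)\log\si$ we have $b>0$, and the complement of this set contributes $O(\si^{-q-2})$ to $I$ and $J$. Hence $|J|\ls I\log\si$. By \eqref{eq:IJ}, the function $\mathcal K=\si I+J$ satisfies
$$|\dot{\mathcal K}|\ls|\dot I|\log\si+e^{-\si/5}.$$
As $\ell'<0$, the function $I$ is decreasing up to exponentially small errors. So the variation of $\mathcal K$ on $[\si,2\si]$ is at most $CI(\si)\log\si\ls\mathcal K(\si)\si^{-1}\log\si$. Multiplying these estimates over dyadic intervals shows that $\mathcal K$ has a limit $\mathcal K_\infty>0$, and that
\begin{equation}\label{eq:I}
I=\mathcal K_\infty/\si+O(\si^{-2}\log\si).
\end{equation}

We next show that
\begin{equation}\label{eq:J}
J=c_2I+o(1/\si),\qquad\text{where }c_2=\int\Bigl(\log\frac{r^2}\tau-1\Bigr)G\text{ is a constant}.
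\end{equation}
Fix $t$ near $T$ and let $t_1=T-\si^6\tau$. We apply Duhamel's formula on $[t_1,t]$ to
$$(4\pa_t-\Delta)(Sb)=b\,\LL S-2\operatorname{div}(b\na S)+4b\,\pa_tS+S\EE_0 .$$
This gives $Sb=f_0+f$ at time $t$, where $f_0=e^{(t-t_1)\Delta/4}(Sb)(t_1)$. Both $f_0$ and $f$ are bounded, and $|\na f_0|\ls\si^{-3}\tau^{-1/2}$. So $f_0$ contributes $O(\si^{-3})$ to $J-c_2I$.

The first source term is nonpositive. The second and third contribute $O(\tau^{3/2}\si^C)$ to $f$ in $L^1$, because $\|b\na S\|_{L^1}+\|b\,\pa_tS\|_{L^1}\ls\ell L$. The last contributes $O(\tau^{1/4}\si^C)$ in $L^\infty$. Therefore, by \eqref{eq:I},
$$\int|f|G\le-\int fG+O(\tau^{1/5})=I(t_1)-I(t)+O(\tau^{1/5})\ls\si^{-2}\log\si .$$
Splitting the domain as before, we see that $f$ contributes $O(\si^{-2}\log^2\si)$ to $J-c_2I$. This proves \eqref{eq:J}.

Finally, \eqref{eq:IJ} gives $c_1\Lambda|\ell'|=I+\dot J+O(e^{-\si/6})$. Multiply this by $e^{\si_1-\si}$ and integrate over $\si\ge\si_1$. By \eqref{eq:I}, \eqref{eq:J} and an integration by parts, the right side gives $(\mathcal K_\infty+o(1))/\si_1$. The left side gives $(c_1+o(1))\,\si_1\ell/\tau$, evaluated at $\si=\si_1$. The proposition follows with $\kappa=\mathcal K_\infty/c_1$.
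\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We take the solution of Proposition \ref{prop:shoot}. It has degree $n+1$ and energy at most $4\pi(n+1)+O(\de^2)$, where $\de$ is as small as we like.

Since $\zeta_j\to0$, induction on $j$ gives
$$|\rho_j|=(1+o(1))\frac\ell{j(2L)^{j-1}},\qquad|\la_j|=(1+o(1))\frac{\ell^j}{j!\,(2L)^{j(j-1)/2}} .$$
Together with Proposition \ref{prop:rate}, this proves (3). Statement (4) is the second bound in \eqref{eq:basic}. For $r\sim|\la_j|$ the monomials $p_j$ and $p_{j+1}$ dominate all the others, and $p_j/p_{j+1}=z/\la_j$. With the derivative bounds for $g$ in \eqref{eq:basic}, this proves (2).

Away from the origin all derivatives of $u$ are bounded up to time $T$, so $u(t)$ converges smoothly there. The maps $U_{\la(t)}$ have energy $4\pi(n+1)$ and converge smoothly to the identity on $S^2\setminus\{0\}$. So their energy on $\D_R$ tends to $4\pi n+O(R^2)$. By \eqref{eq:ThetaA} and \eqref{eq:basic},
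$$\bigl||du|-|dU_\la|\bigr|\ls\log(e/r)\qquad\text{on }\D_1,$$
and the right side is square integrable. Letting first $t\nearrow T$ and then $R\to0$ shows that exactly $4\pi n$ of the energy of $u$ concentrates at the origin. This proves (1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHK} J.~B. van den Berg, J.~Hulshof and J.~R. King. Formal asymptotics of bubbling in the harmonic map heat flow. \emph{SIAM J. Appl. Math.} 63 (2003).

\bibitem{CDY} K.-C. Chang, W.-Y. Ding and R.~Ye. Finite-time blow-up of the heat flow of harmonic maps from surfaces. \emph{J. Differential Geom.} 36 (1992).

\bibitem{CMM} R.~C\^ote, Y.~Martel and F.~Merle. Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations. \emph{Rev. Mat. Iberoam.} 27 (2011).

\bibitem{DdPW} J.~D\'avila, M.~del Pino and J.~Wei. Singularity formation for the two-dimensional harmonic map flow into $S^2$. \emph{Invent. Math.} 219 (2020). arXiv:1702.05801.

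\bibitem{DingTian} W.~Ding and G.~Tian. Energy identity for a class of approximate harmonic maps from surfaces. \emph{Comm. Anal. Geom.} 3 (1995).

\bibitem{GGT} M.~Guan, S.~Gustafson and T.-P. Tsai. Global existence and blow-up for harmonic map heat flow. \emph{J. Differential Equations} 246 (2009).

\bibitem{HLS} Y.~He, Z.~Li and C.~Song. Refined analysis on finite-time singularities of almost-holomorphic harmonic map flow. arXiv:2610.34132.

\bibitem{vdH} R.~van der Hout. On the nonexistence of finite time bubble trees in symmetric harmonic map heat flows from the disk to the 2-sphere. \emph{J. Differential Equations} 192 (2003).

\bibitem{Jendrej} J.~Jendrej. Construction of two-bubble solutions for energy-critical wave equations. \emph{Amer. J. Math.} 141 (2019).

\bibitem{JK} J.~Jendrej and J.~Krieger. Concentric bubbles concentrating in finite time for the energy critical wave maps equation. Preprint, 2025.

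\bibitem{JLS} J.~Jendrej, A.~Lawrie and W.~Schlag. Continuous in time bubble decomposition for the harmonic map heat flow. \emph{Forum Math. Pi} 13 (2025).

\bibitem{JeongKim} U.~Jeong and T.~Kim. Classification for the $2$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension $6$. arXiv:2609.27683.

\bibitem{KimMerle} K.~Kim and F.~Merle. On classification of global dynamics for energy-critical equivariant harmonic map heat flow and radial nonlinear heat equation. \emph{Comm. Pure Appl. Math.} 78 (2025).

\bibitem{Kim} T.~Kim. No bubble trees for the $1$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions. arXiv:2608.22447.

\bibitem{KP} J.~Krieger and J.~M. Palacios. Long finite time bubble trees for two co-rotational wave maps. Preprint, 2026.

\bibitem{LiuYang} Q.~Liu and Y.~Yang. Rigidity of the harmonic map heat flow from the sphere to compact K\"ahler manifolds. \emph{Ark. Mat.} 48 (2010).

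\bibitem{Qing} J.~Qing. On singularities of the heat flow for harmonic maps from surfaces into spheres. \emph{Comm. Anal. Geom.} 3 (1995).

\bibitem{RS1} P.~Rapha\"el and R.~Schweyer. Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow. \emph{Comm. Pure Appl. Math.} 66 (2013).

\bibitem{RS2} P.~Rapha\"el and R.~Schweyer. Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow. \emph{Anal. PDE} 7 (2014).

\bibitem{RWW} M.~Rupflin, A.~Waldron and S.~Woodward. Topping's conjecture for solutions of harmonic map flow with isolated bubbles. arXiv:2610.13746.

\bibitem{Samuelian} D.~Samuelian. Nonexistence of finite-time blow-up for the equivariant harmonic map heat flow from $B^2$ to $S^2$. arXiv:2606.24555.

\bibitem{SW} C.~Song and A.~Waldron. Harmonic map flow for almost-holomorphic maps. arXiv:2009.07242.

\bibitem{Struwe} M.~Struwe. On the evolution of harmonic mappings of Riemannian surfaces. \emph{Comment. Math. Helv.} 60 (1985).

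\bibitem{ToppingTree} P.~Topping. An example of a nontrivial bubble tree in the harmonic map heat flow. In \emph{Harmonic morphisms, harmonic maps, and related topics}, Chapman \& Hall/CRC, 2000.

\bibitem{ToppingWinding} P.~Topping. Winding behaviour of finite-time singularities of the harmonic map heat flow. \emph{Math. Z.} 247 (2004).

\end{thebibliography}

\end{document}
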